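\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{tho}{Theorem}[section]
\newtheorem{lem}[tho]{Lemma}
\newtheorem{pro}[tho]{Proposition}
\newtheorem{cor}[tho]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\Ce}{\mathsf C}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\im}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Berry--Esseen and local limit theorems for directed polymers]{Sharp Berry--Esseen and Local Limit Theorems for Directed Polymers in Intermediate Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The free energy of the $(1+1)$-dimensional directed polymer at inverse temperature of order $n^{-1/4}$ converges in law to the solution of the KPZ equation. We determine the speed of this convergence. After an explicit adjustment of the limiting coupling constant, the Kolmogorov distance is $O(n^{-3/4}\log n)$, and this order is optimal. The same rate holds in a local limit theorem on intervals of any polynomially small length, even for two-valued disorder. If the disorder has a regular density, it also holds for densities and in total variation. Without the adjustment, the order is exactly $n^{-1/4}$ for skewed disorder, and exactly $n^{-1/2}$ for Gaussian or Rademacher disorder.
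\end{abstract}

\maketitle

\section{Introduction}

We study the partition function of the directed polymer,
\begin{equation}\label{poly}
Z_n=\mathbf E^S\Big[\prod_{i=0}^n w(i,S_i)\Big],
\end{equation}
and its scaling limit, the stochastic heat equation with space-time white noise $\xi$,
\begin{equation}\label{S-H-E}
\partial_tu=\tfrac12\partial_{xx}u+\gamma u\,\xi,\qquad u(0,\cdot)=\delta_0 .
\end{equation}
The weights $w=1+\eta>0$ are i.i.d., with a law depending on $n$. Every visited site, including the origin, carries a weight. In the \emph{line case}, $S$ is a simple random walk started at $0$, and $\cZ_\gamma=\int u(1,x)\ud x$. In the \emph{point case}, $S$ is conditioned on $S_n=x_n$, where $x_n\equiv n\pmod 2$ and $x_n=O(\sqrt n)$, and $\cZ_\gamma=\sqrt{2\pi}\,u(1,0)$. Up to an additive constant, $\log\cZ_\gamma$ has the one-point law of the KPZ equation with flat or narrow wedge data. We work in the intermediate disorder regime
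\begin{equation}\label{A}
\E\eta=0,\qquad \sigma^2:=\E\eta^2\asymp n^{-1/2},\qquad \limsup_{n\to\infty}\|\eta\|_q/\sigma<\infty\quad\text{for all }q<\infty .
\end{equation}
The standard example is
\begin{equation}\label{tilt}
w=e^{\beta\omega-\Lambda(\beta)},\qquad \beta=\hat\beta n^{-1/4},\quad\hat\beta>0,
\end{equation}
where $\omega$ has mean $0$ and variance $1$, and $\Lambda(\beta)=\log\E e^{\beta\omega}$ is finite near $0$.

For the weights \eqref{tilt}, Alberts, Khanin and Quastel \cite{AKQ} proved that $Z_n$ converges in law to $\cZ_{\sqrt2\hat\beta}$. In the point case this law was computed in \cite{ACQ}. Caravenna, Sun and Zygouras \cite{CSZ} derived the convergence from a Lindeberg principle for polynomial chaos, building on \cite{MOO}, and moment matching was used in \cite{KQ} to compare with the log-gamma polymer. These Lindeberg bounds compare two discrete environments, while the passage to the continuum remains qualitative. For Gaussian $\eta$, \eqref{poly} is a finite difference scheme for \eqref{S-H-E}. Related schemes with $n$ time steps have strong order $n^{-1/4}$ \cite{DG}, and order almost $n^{-1/2}$ against smooth test functions \cite{BD}. For additive noise, Chen, Cui, Hong and Sheng \cite{CCHS} obtained order $1/2$ for the densities of an exponential Euler scheme.

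To our knowledge, the rate at which the distribution function of $\log Z_n$ converges has remained open, and no local limit theorem for $\log Z_n$ was known. (In \cite{JL} and related work, that name refers to a different statement, a factorization of the partition function.) We settle both questions. Put
\begin{equation}\label{gam}
\gamma_n^2=2\sqrt{n+1}\,\frac{\sigma^2}{1+\sigma^2},\qquad r_n=n^{-3/4}\log n .
\end{equation}
Let $d_K$ be the Kolmogorov distance, which is unchanged by taking logarithms.

\begin{tho}\label{T1}
Assume \eqref{A}. In both cases, the following statements hold for all large $n$, with constants independent of $n$.
\begin{enumerate}
\item[(i)] $d_K(Z_n,\cZ_{\gamma_n})\le Cr_n$.
\item[(ii)] For every $L,y_0>0$ there is $C$ such that, whenever $|y|\le y_0$ and $n^{-L}\le\ell\le1$,
\[
\big|\PP(y\le\log Z_n\le y+\ell)-\PP(y\le\log \cZ_{\gamma_n}\le y+\ell)\big|\le C\ell\, r_n .
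\]
\item[(iii)] Let $\eta'$ satisfy \eqref{A} with the same $\sigma$, and suppose that $|\E\eta^3-\E\eta'^3|\ge c\sigma^3$. Then its partition function satisfies $d_K(Z_n,Z_n')\ge c'r_n$.
\end{enumerate}
\end{tho}

By (iii), no approximation that depends on the disorder only through $\sigma$ can improve the order in (i). No smoothness of the law of $w$ is needed in Theorem \ref{T1}. With a little smoothness, the densities themselves converge.

\begin{tho}\label{T2}
Assume \eqref{A}. Suppose that $\log w$ has a density $g_n$ with $\|g_n(\cdot+t)-g_n\|_{L^q}\le n^L|t|^\alpha$ for some fixed $L,\alpha>0$ and all $t$. Let $\varrho_n$ and $\bar\varrho_n$ be the densities of $\log Z_n$ and $\log\cZ_{\gamma_n}$. If $q=1$, then $\|\varrho_n-\bar\varrho_n\|_{L^1(\R)}\le Cr_n$. If $q=\infty$, then $\sup_{|y|\le y_0}|\varrho_n(y)-\bar\varrho_n(y)|\le C(y_0)r_n$ for every $y_0$.
\end{tho}

\begin{cor}\label{C1}
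Consider the weights \eqref{tilt}, and let $c_3,c_4$ be the third and fourth cumulants of $\omega$. Then $d_K(Z_n,\cZ_{\sqrt2\hat\beta})$ is of exact order $n^{-1/4}$ if $c_3\neq0$, and of exact order $n^{-1/2}$ if $c_3=0$ and $c_4\ne6/7$. In the remaining case it is $O(r_n)$.
\end{cor}

These results concern $\beta\asymp n^{-1/4}$. They do not address the Tracy--Widom conjecture of \cite{AKQ} for larger $\beta$.

We follow the strategy of \cite{CCHS}, which originates in \cite{BT} for ordinary stochastic equations. One connects the two models by intermediate ones and dominates their derivatives by Green functions. Malliavin integration by parts, valid uniformly along the way, then makes the weak error independent of the smoothness of the test function. Two further ingredients are needed here. First, we interpolate between the two Green functions themselves. The errors of order $n^{-1/2}$ then cancel for the choice \eqref{gam}. The combination $\sigma^2/(1+\sigma^2)$ is familiar from two-replica computations; compare \cite{TLD} for the log-gamma polymer. Second, discrete weights admit no Malliavin calculus. We prove a substitute at high frequencies by adapting a classical argument for symmetric statistics \cite{vZ}.

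Section \ref{S2} collects facts on Green functions and Malliavin calculus. Section \ref{S3} sets up the interpolation and proves the regularity estimates. The weak error is bounded in Section \ref{S4}, and the main results are deduced in Section \ref{S5}. The proofs of the deterministic lemmas are in the Appendix.

\section{Preliminaries}\label{S2}

Let $T=n+1$ and $\kappa=n^{-1/4}$. Constants in $\lesssim$ and $O(\cdot)$ do not depend on $n$, which is assumed large. We write $O(n^{-\infty})$ for a quantity that is $O(n^{-L})$ for every $L$.

We use lattice units. Points $a=(t_a,x_a)$ range over $(0,T)\times\R$, and $\|a\|=|t_a|^{1/2}+|x_a|$. A \emph{site} is a pair $z=(i,x)$ of integers with $0\le i\le n$ and $x\equiv i\pmod 2$; we call $i$ its row. The cells $\Ce_z=[i,i+1)\times[x-1,x+1)$ have area $2$ and tile the strip. A function that is constant on cells is identified with a function of $z$. Let $p(z)$ be the probability that the unconditioned walk visits $z$. Let $G(t,x)=(2\pi t)^{-1/2}e^{-x^2/2t}$ for $t>0$, and $G=0$ otherwise.

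\subsection{Green functions}
Put $\phi_0(a)=G(a)$ and $K_0(a,b)=G(b-a)$. For $a\in\Ce_z$ and $b\in\Ce_{z'}$, put $\phi_1(a)=p(z)/2$. Put $K_1(a,b)=p(z'-z)/2$ if $z'$ lies in a later row than $z$, and $K_1(a,b)=0$ otherwise. Both kernels vanish unless $t_a<t_b$.

In the line case set $\psi_0=\psi_1=1$. In the point case set
\[
\psi_j(b)=\phi_j(a_*-b)/N,\qquad a_*=(T,x_n),\qquad N=p(n,x_n)/2\asymp n^{-1/2}.
\]
The reflection $a\mapsto a_*-a$ maps cells to cells and exchanges $\phi_j$ with $N\psi_j$. It preserves $K_j$ when the two arguments are swapped. Thus the point case is symmetric under time reversal.

We use the following majorants, as functions of $c=(\tau,y)$ with $\tau\ge0$:
\[
M(c)=\frac1{\|c\|},\qquad E_j(c)=(1+\tau)^{-j/2}\Big(1+\frac{|y|}{\sqrt{1+\tau}}\Big)^{-3},\qquad R=E_2+\mathbf 1_{\{\tau<2\}}G .
\]
Note that $M\le\tau^{-1/2}$ and $R\lesssim(1+\tau)^{-1/2}M$. A bounded shift of $c$ changes $E_j$ by a bounded factor. Define
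\[
Q(z'-z)=\iint_{\Ce_z\times\Ce_{z'}}(K_1^2-K_0^2),\qquad Q^\circ(z)=\int_{\Ce_z}(\phi_1^2-\phi_0^2).
\]

\begin{lem}\label{Green}
{\rm(a)} $K_0+K_1\lesssim M(b-a)$ and $|K_1-K_0|\lesssim R(b-a)$. Likewise $\phi_0+\phi_1\lesssim M$ and $|\phi_1-\phi_0|\lesssim R$.

{\rm(b)} We have $|Q|+|Q^\circ|\lesssim E_4$ and
\[
\Big|\iint_{\Ce_z\times\Ce_{z'}}(K_1-K_0)\Big|\lesssim E_3(z'-z),\qquad \Big|\int_{\Ce_z}(\phi_1-\phi_0)\Big|\lesssim E_3(z).
\]

{\rm(c)} Summing over the sites in rows $0,\dots,J$ gives
\[
\sum Q(z)=-1+O\big((1+J)^{-1/2}\big),\qquad \sum Q^\circ(z)=O\big((1+J)^{-1/2}\big).
\]
\end{lem}

Set $\mu(a)=M(a)$ and $e_-(a)=t_a^{-1/4}$. In the line case set $\nu(b)=1$ and $e_+(b)=\kappa$. In the point case set $\nu(b)=\sqrt n\,M(a_*-b)$ and $e_+(b)=(T-t_b)^{-1/4}$. Write $e(a,b)=e_-(a)+e_+(b)$, and note that $e_\pm\gtrsim\kappa$. For a function $k\ge0$ on $(0,T)\times\R$, let
\[
[k]=\int k+n^{3/2}\sup_{\tau\ge T/3}k .
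\]
Direct integration gives
\begin{equation}\label{norms}
[M^2]+[(1+\tau)E_4]\lesssim\sqrt n,\quad [\tau^{-1/4}M^2]\lesssim n^{1/4},\quad[\tau^{-1/2}R]\lesssim\log n,\quad[\tau^{-1/4}E_3]\lesssim1 .
\end{equation}

\begin{lem}\label{conv}
{\rm(a)} With $*$ denoting space-time convolution over positive times,
\[
(M^2)^{*(j+1)}\le \frac{C^{j+1}\tau^{j/2}}{\Gamma((j+1)/2)}\,M^2,\qquad R^2*M^2\lesssim M^2,\qquad\int R^2\lesssim1 .
\]

{\rm(b)} For every $k\ge0$,
\[
\iint_{t_a<t_b}\mu(a)^2k(b-a)\nu(b)^2e(a,b)\lesssim n^{1/4}[k],\qquad \int k\,\nu^2e_+\lesssim n^{-1/4}[k].
\]
Without the factors $e$ and $e_+$, the bounds are $\sqrt n\,[k]$ and $[k]$.
\end{lem}

\subsection{Malliavin calculus associated to white noise}
Let $\xi$ be a white noise on $(0,T)\times\R$. We write $D$ for the Malliavin derivative, $\delta$ for its adjoint, and $\|\cdot\|_{l,q}$ for the Sobolev norms. We use duality, H\"older's inequality for these norms, and the continuity of $\delta$, all from \cite[Sections 1.3--1.5]{Nu}.

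If $X$ has chaos components $X^{(k)}$, we write
\[
X=\cO(v)\qquad\text{if}\qquad\sum_{k\ge0}\lambda^k\|X^{(k)}\|_2\le C_\lambda v\quad\text{for every }\lambda\ge1 .
\]
By hypercontractivity and Meyer's inequalities, this implies $\|X\|_{l,q}\lesssim v$ for all $l,q$.

There is a second consequence. Suppose that $X$ is a multilinear polynomial in the variables $\sigma\xi(\Ce_z)/\sqrt2$. Replace these by independent centered variables of variance $\sigma^2$ whose $L^q$ norms are $O(\sigma)$. The $L^2$ norm of the part of degree $k$ is unchanged, and its $L^q$ norm is at most $C_q^k$ times its $L^2$ norm \cite[Section 3]{MOO}. Hence $X=\cO(v)$ implies $\|X\|_q\lesssim v$ after any such replacement.

Finally, Moreno Flores \cite[Theorem 1]{MF} proved that $\E\cZ_\gamma^{-q}<\infty$ for all $\gamma,q>0$ in the point case. For $\gamma'<\gamma$, the variable $\cZ_{\gamma'}$ can be realized as a conditional expectation of $\cZ_\gamma$. By shear invariance, the line partition function is an average of variables with the law of the point one. Jensen's inequality therefore gives, in both cases,
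\begin{equation}\label{neg}
\sup_{\gamma\le\gamma_0}\E\cZ_\gamma^{-q}<\infty\qquad\text{for all }\gamma_0,q>0 .
\end{equation}

\section{Technical estimates}\label{S3}

For $F\in C^7(\R)$ put $\|F\|_{C^7}=\max_{0\le j\le7}\|F^{(j)}\|_\infty$ and
\[
\cN(F)=\|F\|_\infty+n^{-1/8}\|F\|_{C^7}.
\]
This section prepares the proof of the following weak error bound. For functions that are smooth on a small polynomial scale, its right side depends only on $\|F\|_\infty$.

\begin{tho}\label{weak}
Assume \eqref{A}. If $\cN(F)<\infty$ and $f\in\{F,F'\}$, then
\[
|\E f(Z_n)-\E f(\cZ_{\gamma_n})|\lesssim r_n\,\cN(F).
\]
\end{tho}

\subsection{Error decomposition}
For $s\in[0,1]$ let $K_s=(1-s)K_0+sK_1$, and define $\phi_s,\psi_s$ in the same way. Let $\kappa_s^2=2\sigma^2(1+\sigma^2)^{s-1}$, so that $\kappa_s\asymp\kappa$ and $\kappa_s/\kappa_1=1+O(n^{-1/2})$. Put
\[
\cS_s(u,v)=\sum_{k\ge1}\kappa_s^k\int u(a_1)K_s(a_1,a_2)\cdots K_s(a_{k-1},a_k)v(a_k)\,\xi(\mathrm da_1)\cdots\xi(\mathrm da_k),
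\]
and define
\begin{align*}
X_s&=1+\cS_s(\phi_s,\psi_s),& H_s(a,b)&=\cS_s(K_s(a,\cdot),K_s(\cdot,b)),\\
A_s^\circ(a)&=\cS_s(\phi_s,K_s(\cdot,a)),\quad A_s=\phi_s+A_s^\circ,& B_s(b)&=\psi_s(b)+\cS_s(K_s(b,\cdot),\psi_s).
\end{align*}
Expanding the product in \eqref{poly} shows that $X_1$ is the polymer with Gaussian variables $\eta(z)=\sigma\xi(\Ce_z)/\sqrt2$. The fields $A_1,B_1,H_1$ are constant on cells.

Set $\cZ=X_0$ in the line case, and $\cZ=1+(X_0-1)N/G(a_*)$ in the point case. By scaling and shear invariance, $\cZ$ has the law of $\cZ_\gamma$ with $\gamma^2=\kappa_0^2\sqrt T=\gamma_n^2$. Stirling's formula gives $N/G(a_*)=1+O(1/n)$.

All chains in $\cS_s$ are ordered in time. Hence, for $t_a<t_b$,
\[
D_aX_s=\kappa_sA_s(a)B_s(a),\qquad D_aD_bX_s=\kappa_s^2A_s(a)\,(K_s+H_s)(a,b)\,B_s(b).
\]
Differentiating the coupling and each kernel in turn gives
\begin{align*}
\partial_sX_s={}&\tfrac12\log(1+\sigma^2)\,\delta(DX_s)+\kappa_s^2\,\delta^2\big(A_s(a)(K_1-K_0)(a,b)B_s(b)\big)\\
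&+\kappa_s\,\delta\big((\phi_1-\phi_0)B_s\big)+\kappa_s\,\delta\big(A_s(\psi_1-\psi_0)\big).
\end{align*}
These series converge in $L^2$, uniformly in $s$, by the bounds in the proof of Lemma \ref{fields} below. Define
\begin{align*}
V_s(a,b)&=\E[f''(X_s)A_s(a)^2B_s(b)^2],\\
W_s(a,b)&=\E[f''(X_s)A_s(a)^2H_s(a,b)B_s(b)^2]+\E[f'''(X_s)A_s(a)^2B_s(a)A_s(b)B_s(b)^2].
\end{align*}
By duality, $\frac{\mathrm d}{\mathrm ds}\E f(X_s)=I_1+I_2+I_3+I_4$, where
\begin{equation}\label{dec}
\begin{aligned}
I_1&=\tfrac12\log(1+\sigma^2)\,\kappa_s^2\int V_s(a,a)\ud a,\\
I_2&=\kappa_s^4\iint(K_1-K_0)(K_sV_s+W_s),\\
I_3&=\kappa_s^2\int(\phi_1-\phi_0)(a)\,\E[f''(X_s)A_s(a)B_s(a)^2]\ud a,\\
I_4&=\kappa_s^2\int(\psi_1-\psi_0)(a)\,\E[f''(X_s)A_s(a)^2B_s(a)]\ud a .
\end{aligned}
\end{equation}

\subsection{Regularity of derivatives}
From now on, $\tau=t_b-t_a$ in expressions involving two points.

\begin{lem}\label{fields}
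Uniformly in $s$ and in the points,
\begin{align*}
X_s&=\cO(1),& X_s-X_1&=\cO(\kappa),\\
H_s(a,b)&=\cO\big(\kappa\tau^{1/4}M(b-a)\big),& (H_s-H_1)(a,b)&=\cO\big(\kappa M(b-a)\big),\\
A_s^\circ(a)&=\cO\big(\kappa t_a^{1/4}\mu(a)\big),& A_s^\circ-A_1^\circ&=\cO(\kappa\mu),\\
A_s&=\cO(\mu),& A_s-A_1&=\cO(e_-\mu),\\
B_s&=\cO(\nu),& B_s-B_1&=\cO(e_+\nu).
\end{align*}
Moreover,
\begin{equation}\label{hold}
B_1(a)-B_1(b)=\cO\big(\kappa(1+\|a-b\|)^{1/2}\big)
\end{equation}
for all $a,b$ in the line case, and for $t_a,t_b\le5T/6$ in the point case.
\end{lem}

\begin{proof}
By Lemma \ref{Green}(a), the $k$-th chaos of $H_s(a,b)$ has squared norm at most $C^k\kappa^{2k}(M^2)^{*(k+1)}(b-a)$. By Lemma \ref{conv}(a), this is at most
\[
C^k(\kappa^2\sqrt\tau)^kM(b-a)^2/\Gamma((k+1)/2).
\]
Since $\kappa^2\sqrt\tau\lesssim1$, summing over $k\ge1$ gives the bound on $H_s$.

For $H_s-H_1$, change the $k+1$ kernels one at a time. Each resulting term has squared norm at most
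\[
C^k\kappa^{2k}\,R^2*(M^2)^{*k}\lesssim C^k\kappa^{2k}(M^2)^{*k}\le C^k\kappa^2M^2/\Gamma(k/2).
\]
Changing $\kappa_s^k$ to $\kappa_1^k$ has relative size at most $C^kn^{-1/2}$, which is smaller.

The same computation applies to $A_s^\circ$. In the point case, $B_s-\psi_s$ and $X_s-1$ are $N^{-1}$ times chains of the same type ending at $a_*$. In the line case we integrate the bounds over the last variable, using $\int R^2\lesssim1$. The last two lines of the display follow by adding the deterministic terms, because $R\lesssim\tau^{-1/4}M$.

In the range of \eqref{hold} we have $\nu\lesssim1$ and $B_1-B_0=\cO(\kappa)$. It therefore suffices to show $B_0(a)-B_0(b)=\cO(\kappa\|a-b\|^{1/2})$ when $\|a-b\|\le\sqrt n$. We have $|\psi_0(a)-\psi_0(b)|\lesssim\|a-b\|/\sqrt n$. For any $\lambda$, the $k$-th chaos of the difference has squared norm at most
\[
C_\lambda\lambda^{-k}\kappa^2\int\big(G(c-a)-G(c-b)\big)^2\nu(c)^2\ud c .
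\]
The region where $\nu\lesssim1$ contributes $O(\|a-b\|)$ to the integral, by the standard $L^2$ estimate for increments of the heat kernel. In the point case there remains the region $t_c>11T/12$. There the increment of $G$ is $O(\|a-b\|/n)$ and $\int\nu^2\lesssim n^{3/2}$, so the contribution is again $O(\|a-b\|)$.
\end{proof}

In particular, $X_0-\cZ=\cO(1/n)$ and $X_s-\cZ=\cO(\kappa)$.

\subsection{Regularity of densities}

\begin{lem}\label{IBP}
There are $l,q$ with the following property. If $X-\cZ=\cO(\kappa)$ and $0\le j\le7$, then for every $\Xi\in\mathbb D^\infty$,
\[
|\E[F^{(j)}(X)\,\Xi]|\lesssim\cN(F)\,\|\Xi\|_{l,q}.
\]
For $X=\cZ$ the bound holds with $\|F\|_\infty$ in place of $\cN(F)$, and for every $j$, with $l,q$ depending on $j$. The density of $\cZ$ is bounded in the Schwartz space, uniformly in $n$.
\end{lem}

\begin{proof}
We first bound the Malliavin derivative from below, using positivity as in \cite{CCHS}. Up to a factor $1+O(1/n)$, $D_a\cZ$ equals $\kappa_0\phi_0(a)\psi_0(a)\bar A(a)\bar B(a)$. Here $\bar A=A_0/\phi_0$ and $\bar B=B_0/\psi_0$ are independent normalized continuum partition functions, whose rescaled couplings are at most $\gamma_n$. On the box $[T/3,2T/3]\times[-\sqrt T,\sqrt T]$ we have $\phi_0\psi_0\gtrsim n^{-1/2}$. So $\|D\cZ\|^2$ is at least a constant times the average of $(\bar A\bar B)^2$ over the box. By Jensen's inequality and \eqref{neg}, $\|D\cZ\|^{-1}$ is bounded in every $L^q$. Hence $h=D\cZ/\|D\cZ\|^2$ is bounded in every Sobolev norm.

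Write $\langle DX,h\rangle=1-r$, where $r=\langle D(\cZ-X),h\rangle$ has Sobolev norms $O(\kappa)$. For $j\ge1$, duality gives
\[
\E[F^{(j)}(X)\Xi]=\E[F^{(j-1)}(X)\,\delta(\Xi h)]+\E[F^{(j)}(X)\,\Xi\, r].
\]
The last term is $O(\kappa\|F\|_{C^7}\|\Xi\|_2)$, and it vanishes if $X=\cZ$. Induction on $j$ proves both bounds. Taking $F(x)=e^{\im\theta x}$ and $\Xi=\cZ^k$ shows that the characteristic function of $\cZ$ is bounded in the Schwartz space.
\end{proof}

\section{Weak convergence analysis}\label{S4}

We now prove Theorem \ref{weak}. By homogeneity we may assume $\cN(F)=1$.

\subsection{Gaussian weights}
We show that
\begin{equation}\label{gauss}
|\E f(X_1)-\E f(\cZ)|\lesssim r_n .
\end{equation}
By Lemma \ref{IBP} and H\"older's inequality, an expectation of $f^{(j)}(X_s)$ times a product of fields is bounded by the product of their majorants in Lemma \ref{fields}. To compare it with the same expression at $s=1$, we change one factor at a time. For the first factor we use
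\[
f^{(j)}(X_s)-f^{(j)}(X_1)=(X_s-X_1)\int_0^1f^{(j+1)}\big(X_1+u(X_s-X_1)\big)\ud u .
\]
The same identity for $X_0$ and $\cZ$ gives $\E f(X_0)-\E f(\cZ)=O(1/n)$. It remains to integrate \eqref{dec} over $s$. Put
\[
\bar V=\int V_1(a,a)\ud a=2\sum_zV_1(z,z).
\]
Then $|\bar V|\lesssim\int\mu^2\nu^2\lesssim\sqrt n$.

\subsubsection{Estimate of $I_1$}
We have $|V_s(a,a)-V_1(a,a)|\lesssim\mu^2\nu^2(e_-+e_+)$. By Lemma \ref{conv}(b) and \eqref{norms}, this has integral $O(n^{1/4})$. The prefactor in $I_1$ is $O(1/n)$ and $\kappa_1^2=2\sigma^2$. Therefore
\begin{equation}\label{I1}
\int_0^1I_1\ud s=\sigma^4\bar V+O(n^{-3/4}).
\end{equation}

\subsubsection{Estimate of $I_2$}
Let $t_a<t_b$. In the point case one of $t_b$ and $T-t_a$ is at least $T/2$, so
\[
\nu(a)\mu(b)\lesssim t_b^{-1/2}+(T-t_a)^{-1/2}.
\]
In the line case, $\nu(a)\mu(b)\le t_b^{-1/2}$. Now $t_b\ge\max(\tau,t_a)$ and $T-t_a\ge\max(\tau,T-t_b)$. Hence both $\nu(a)\mu(b)$ and $\kappa\tau^{1/4}M(b-a)$ are bounded by a constant times
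\[
\min\{\tau^{-1/2},\,\tau^{-1/4}e(a,b)\}.
\]
Also $e_-(b)\le e_-(a)$ and $e_+(a)\le e_+(b)$. Writing $\mu^2\nu^2$ for $\mu(a)^2\nu(b)^2$, we obtain
\begin{equation}\label{VW}
\begin{aligned}
|V_s|&\lesssim\mu^2\nu^2,& |V_s-V_1|&\lesssim\mu^2\nu^2e,\\
|W_s|&\lesssim\mu^2\nu^2\min\{\tau^{-1/2},\tau^{-1/4}e\},\qquad& |W_s-W_1|&\lesssim\mu^2\nu^2\tau^{-1/2}e .
\end{aligned}
\end{equation}
Since $K_s\lesssim\tau^{-1/2}$, Lemma \ref{conv}(b) shows that replacing $\kappa_s,V_s,W_s$ by $\kappa_1,V_1,W_1$ in $I_2$ costs
\[
O\big(\kappa^4n^{1/4}[\tau^{-1/2}R]\big)=O(r_n).
\]
The function $W_1$ is constant on pairs of cells. Lemmas \ref{Green}(b) and \ref{conv}(b) therefore bound its contribution by
\[
C\kappa^4\iint_{t_a<t_b} E_3(b-a)|W_1(a,b)|\lesssim\kappa^4n^{1/4}[\tau^{-1/4}E_3]\lesssim n^{-3/4}.
\]
As $\int_0^1(K_1-K_0)K_s\ud s=\frac12(K_1^2-K_0^2)$, we are left with
\begin{equation}\label{I2a}
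\int_0^1I_2\ud s=2\sigma^4\sum_{z,z'}Q(z'-z)V_1(z,z')+O(r_n).
\end{equation}
Here $z$ and $z'$ lie in rows $i\le i'$. We claim that
\begin{equation}\label{diag}
\sum_{z,z'}Q(z'-z)V_1(z,z')=-\sum_zV_1(z,z)+O(n^{1/4}).
\end{equation}

Let $J=\lfloor n/7\rfloor$. In the line case put $\chi\equiv1$. In the point case let $\chi$ equal $1$ on $[0,T/3]$ and $0$ on $[2T/3,T]$, and be linear in between. Split each term according to
\[
1=\chi(i)+(1-\chi(i'))+(\chi(i')-\chi(i)).
\]
The last summand, together with all pairs with $i'-i>J$, contributes at most
\[
Cn^{-1}\iint_{t_a<t_b}\mu^2\nu^2(1+\tau)E_4\lesssim1 .
\]
If $\chi(i)\neq0$ and $i'-i\le J$, then \eqref{hold} applies and gives
\[
|V_1(z,z')-V_1(z,z)|\lesssim\kappa(1+\|z'-z\|)^{1/2}\inf_{\Ce_z}\mu^2 .
\]
Since $\sum_zE_4(z)(1+\|z\|)^{1/2}\lesssim1$, these errors add up to $O(\kappa\sqrt n)=O(n^{1/4})$. By Lemma \ref{Green}(c), the remaining sum of $Q(z'-z)$ over $z'$ is $-1+O((1+n-i)^{-1/2})$. The resulting error is at most
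\[
C\int\mu(a)^2(T-t_a)^{-1/2}\ud a\lesssim1 .
\]
So the first summand contributes $-\sum_z\chi(i)V_1(z,z)+O(n^{1/4})$. The second summand occurs only in the point case. By time reversal it contributes $-\sum_{z'}(1-\chi(i'))V_1(z',z')+O(n^{1/4})$. This proves \eqref{diag}.

By \eqref{I2a} and \eqref{diag}, $\int_0^1I_2\ud s=-\sigma^4\bar V+O(r_n)$. The main term cancels that of \eqref{I1}.

\subsubsection{Estimates of $I_3$ and $I_4$}
Write the expectation in $I_3$ as $\phi_sV_s^\circ+W_s^\circ$, where
\[
V_s^\circ(a)=\E[f''(X_s)B_s(a)^2],\qquad W^\circ_s(a)=\E[f''(X_s)A_s^\circ(a)B_s(a)^2].
\]
Replacing $\kappa_s,V_s^\circ,W_s^\circ$ by their values at $s=1$ costs at most
\[
C\kappa^2\int R\,\mu\,\nu^2e_+\lesssim\kappa^3[\tau^{-1/2}R]\lesssim r_n .
\]
The function $W_1^\circ$ is constant on cells, and $|W_1^\circ|\lesssim\kappa t_a^{-1/4}\nu^2$. Its contribution is thus $O(\kappa^3[\tau^{-1/4}E_3])=O(n^{-3/4})$.

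After integration in $s$ there remains $\sigma^2\sum_zQ^\circ(z)V_1^\circ(z)$. The rows beyond $J$ contribute $O(n^{-1}[(1+\tau)E_4])=O(n^{-1/2})$ to this sum. In the other rows, \eqref{hold} lets us replace $V_1^\circ(z)$ by $V_1^\circ(0)$ with total error $O(\kappa)$. Finally, $\sum Q^\circ=O(n^{-1/2})$ by Lemma \ref{Green}(c). Hence $\int_0^1I_3\ud s=O(r_n)$.

The term $I_4$ vanishes in the line case, and is the time reversal of $I_3$ in the point case. This proves \eqref{gauss}.

\subsection{General weights}
Regard the partition function $Z$ as a multilinear polynomial in the finitely many variables $\eta(z)$ that the walk can reach. Let $U_z$ and $U_{zz'}$ be its first and second partial derivatives, and let $\hat z$ be the center of $\Ce_z$. Then $U_z=2A_1(z)B_1(z)$, and $U_{zz'}=0$ if $z$ and $z'$ lie in the same row.

Call an array \emph{mixed} if each variable is taken from one of two independent arrays with variance $\sigma^2$ and moments as in \eqref{A}. By Lemma \ref{fields} and Section 2.2, for every mixed array and $z'$ in a later row than $z$,
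\[
\|U_z\|_q\lesssim v_z:=\mu(\hat z)\nu(\hat z),\qquad\|U_{zz'}\|_q\lesssim v_{zz'}:=\mu(\hat z)M(z'-z)\nu(\hat z').
\]
We have $\sum_zM(\hat z)^3\lesssim\log n$ and $\sum_zM(\hat z)^4\lesssim1$. In the point case one of the time lags in each product is at least $T/3$, and the corresponding factor cancels the $\sqrt n$ in $\nu$. Thus, in both cases,
\begin{equation}\label{sums}
\sum_zv_z^3\lesssim\log n,\qquad\sum_zv_z^4\lesssim1,\qquad\sum_{z,z'}v_{zz'}^3\lesssim\log^2n .
\end{equation}

Exchange $\eta(z)$ for $\eta'(z)$ one site at a time. The function $Z$ is affine in $\eta(z)$, with slope $U_z$ independent of $\eta(z)$. Taylor's formula and \eqref{sums} give
\begin{equation}\label{lind}
\E f(Z(\eta))-\E f(Z(\eta'))=\frac{\E\eta^3-\E\eta'^3}6\sum_z\E_z[f'''(Z)U_z^3]+O(n^{-1}\|f^{(4)}\|_\infty),
\end{equation}
where $\E_z$ refers to the mixed array at the moment when $z$ is exchanged.

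Take $\eta'$ Gaussian. In each $\E_z$, exchange the remaining non-Gaussian variables as well. The third derivative of $f'''(Z)U_z^3$ in $\eta(z')$ is at most
\[
C\|F\|_{C^7}\big(|U_zU_{z'}|+|U_{zz'}|\big)^3 .
\]
By \eqref{sums}, this second exchange alters the right side of \eqref{lind} by $O(\sigma^6\log^2n\,\|F\|_{C^7})$. For the Gaussian array, Lemma \ref{IBP} gives $|\E[f'''(X_1)U_z^3]|\lesssim v_z^3$. Since $\|F\|_{C^7}\le n^{1/8}$, we conclude that
\[
|\E f(Z_n)-\E f(X_1)|\lesssim\sigma^3\log n+n^{-7/8}\lesssim r_n .
\]
Together with \eqref{gauss}, this proves Theorem \ref{weak}. \qed

\section{Convergence of Distributions and Densities}\label{S5}

Fix $\ep=1/64$. In this section $Z=Z_n$, and $B(z)$ is the field $B_1(z)$ evaluated at the actual variables $\eta$.

\subsection{High frequencies}

\begin{pro}\label{high}
There is an event $\cG$ such that
\[
\PP(\cG^c)\lesssim r_n,\qquad\PP\big(\cG^c\cap\{Z>2n^{-\ep/16}\}\big)=O(n^{-\infty}),
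\]
and, for every $L$,
\[
\sup_{n^\ep\le|\theta|\le n^L}\big|\E[\mathbf 1_\cG\, e^{\im\theta Z}]\big|=O(n^{-\infty}).
\]
\end{pro}

\begin{proof}
Let $m\le m_0:=\lfloor n^{1-3\ep}\rfloor$. Let $\mathcal F_m$ be generated by the rows after $m$, and put $B^m(z)=\E[B(z)\mid\mathcal F_m]$. Let $Z^{[k]}$ be the part of $Z$ of degree $k$ in the variables of rows $0,\dots,m$. Then $Z^{[0]}=\E[Z\mid\mathcal F_m]$, and for $k\ge1$,
\[
Z^{[k]}=\sum_{z_1,\dots,z_k}p(z_1)p(z_2-z_1)\cdots p(z_k-z_{k-1})\,\eta(z_1)\cdots\eta(z_k)\,B^m(z_k),
\]
where the rows increase strictly and are at most $m$. The sum $\sum_{j\ge k}Z^{[j]}$ is given by the same formula with $B$ in place of $B^m$.

In these rows, $\|B(z)\|_q\lesssim1$ and $\sum_z p(z)^2\lesssim\sqrt m$. Applying Burkholder's inequality $k$ times, backwards in time, gives
\begin{equation}\label{block}
\|Z^{[k]}\|_q+\Big\|\sum_{j\ge k}Z^{[j]}\Big\|_q\le C_{k,q}(m/n)^{k/4}.
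\end{equation}

Set $Y=\E[Z\mid\mathcal F_{m_0}]$ and $\cG=\{Y\ge n^{-\ep/16}\}$. We have $Z=w(0,0)B(0)$. By \eqref{block} and \eqref{hold}, the differences $Z-Y$ and $B(z)-Y$, for $\|z\|\le2\sqrt{m_0}$, are $O(n^{-3\ep/4})$ in every $L^q$. By conditioning, so is $B^m(z)-Y$. Therefore, outside an event of probability $O(n^{-\infty})$,
\begin{equation}\label{flat}
|Z-Y|,\ |B(z)-Y|,\ |B^m(z)-Y|\le n^{-\ep/2},\qquad Y\le n^{\ep/16}.
\end{equation}
This gives the second assertion. For the first, apply Theorem \ref{weak} to a smooth $F$ lying between the indicators of $(-\infty,2n^{-\ep/16}]$ and $(-\infty,3n^{-\ep/16}]$, with $\cN(F)\lesssim1$. By \eqref{neg}, $\PP(Z\le2n^{-\ep/16})\lesssim r_n$, and so $\PP(\cG^c)\lesssim r_n$.

For the last assertion we use that, by \eqref{A}, there is $c_0>0$ such that
\begin{equation}\label{cf}
|\E e^{\im u\eta/\sigma}|\le e^{-u^2/4}\qquad\text{for }|u|\le c_0 .
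\end{equation}

\textsf{Case 1:} $n^\ep\le|\theta|\le n^{1/4+\ep/8}$. Take $m=\lfloor n^{1+\ep}|\theta|^{-4}\rfloor$. Then
\[
n^{\ep/2}\lesssim m\le m_0,\qquad|\theta|(m/n)^{1/4}\asymp n^{\ep/4},\qquad|\theta|(m/n)^{1/2}\lesssim n^{-\ep/2}.
\]
Fix $L'$. By \eqref{block}, if $d$ is large, the terms $Z^{[k]}$ with $k>d$ can be dropped from $e^{\im\theta Z}$ with an $L^1$ error $O(n^{-L'})$. With the same accuracy, $\exp(\im\theta\sum_{k=2}^dZ^{[k]})$ can be replaced by a Taylor polynomial $\Pi$ of fixed degree.

As a polynomial in the variables $\eta(z)/\sigma$ of rows $0,\dots,m$, $\Pi$ has bounded degree and polynomially many monomials. Its coefficients are $\mathcal F_m$-measurable and have polynomially bounded $L^1$ norms. Moreover,
\[
\theta Z^{[1]}=\sum_zu_z\,\eta(z)/\sigma,\qquad u_z=\theta\sigma p(z)B^m(z).
\]
Consider the sites $z=(i,x)$ with $m/2\le i\le m$ and $|x|\le\sqrt m$. There are of order $m^{3/2}$ of them. Before making the above replacements, restrict to the $\mathcal F_m$-measurable event on which $\cG$ and the bounds on $B^m$ and $Y$ in \eqref{flat} hold. On that event these sites satisfy
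\[
|u_z|\asymp n^{\ep/4}m^{-3/4}Y\lesssim n^{-\ep/16},\qquad\sum u_z^2\asymp n^{\ep/2}Y^2\ge n^{3\ep/8}.
\]
Given $\mathcal F_m$, the expectation of a monomial times $e^{\im\theta Z^{[1]}}$ factorizes over sites. The monomial involves a bounded number of sites, and \eqref{cf} applies to the other sites just considered. So this expectation is $O(\exp(-cn^{3\ep/8}))$. Summing over the monomials gives $\E[\mathbf 1_\cG e^{\im\theta Z}]=O(n^{-L'})$.

\textsf{Case 2:} $n^{1/4+\ep/8}\le|\theta|\le n^L$. Take the single row $i=\lfloor n^{\ep/8}\rfloor$ and condition on all other rows. Then
\[
Z=\sum_x\big(1+\eta(i,x)\big)U_{(i,x)},
\]
and the coefficients are fixed by the conditioning. Each $U_{(i,x)}$ equals $p(i,x)B(i,x)$ times an average of products of $i$ earlier weights. Outside an event of probability $O(n^{-\infty})$, all those weights are within $n^{-1/5}$ of $1$, and the bounds on $B$ and $Y$ in \eqref{flat} hold. On $\cG$ we then have, uniformly in $|x|\le i$,
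\[
u_x:=|\theta|\sigma U_{(i,x)}=(1+o(1))\,\lambda\,p(i,x),\qquad n^{\ep/16}\lesssim\lambda:=|\theta|\sigma Y\le n^{L+1}.
\]
If $\lambda\max_xp(i,x)\le c_0/2$, then every $u_x$ is at most $c_0$, and
\[
\sum_xu_x^2\gtrsim\lambda^2i^{-1/2}\gtrsim n^{\ep/16}.
\]
Otherwise, $\lambda p(i,x)$ decreases from above $c_0/2$ to below $c_0/4$ within the range $0\le x\lesssim\sqrt{i\log n}$. In this range,
\[
\frac{p(i,x+2)}{p(i,x)}=\frac{i-x}{i+x+2}=1-O\big(\sqrt{(\log n)/i}\,\big).
\]
So at least $c\sqrt{i/\log n}$ of the numbers $\lambda p(i,x)$ lie in $[c_0/4,c_0/2]$. In either situation, \eqref{cf} bounds the conditional characteristic function by $\exp(-n^{\ep/20})$.
\end{proof}

\subsection{Upper bounds}
Let $\rho$ be an even Schwartz function whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\rho_\lambda(x)=\lambda\rho(\lambda x)$ and $f^\flat=f*\rho_{n^\ep}$. Since $7\ep<1/8$, we have $\cN(F^\flat)\lesssim\|F\|_\infty$ for every bounded $F$.

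\textit{Proof of Theorem \ref{T1}(i) and (ii).}
Let $|f|\le1$ have Lipschitz constant at most $n^L$. We first show that
\begin{equation}\label{sm}
\E[\mathbf 1_\cG(f-f^\flat)(Z)]=O(n^{-\infty}),\qquad\E(f-f^\flat)(\cZ)=O(n^{-\infty}).
\end{equation}
The second bound holds because the density of $\cZ$ is bounded in the Schwartz space. For the first, take $\lambda=n^{L+L'}$, so that $\|f-f*\rho_\lambda\|_\infty\lesssim n^{-L'}$. The remaining part is $\int f(y)g(y)\ud y$, where
\[
g(y)=\E[\mathbf 1_\cG\,(\rho_\lambda-\rho_{n^\ep})(Z-y)].
\]
The Fourier transform of $g$ is supported in $n^\ep\le|\theta|\le2\lambda$. Hence $\|g\|_\infty=O(n^{-\infty})$ by Proposition \ref{high}. Also $\int_{|y|>n}|g|=O(n^{-\infty})$, by the moment bounds on $Z$ and the decay of $\rho$. This proves \eqref{sm}.

Combining \eqref{sm}, the bound $\PP(\cG^c)\lesssim r_n$, and Theorem \ref{weak} for $f^\flat$, we get
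\begin{equation}\label{lip}
|\E f(Z)-\E f(\cZ)|\lesssim r_n\qquad\text{whenever }|f|\le1\text{ and }\mathrm{Lip}(f)\le n^L .
\end{equation}
The indicator of a half-line lies between two such functions that differ only on an interval of length $O(1/n)$. As $\cZ$ has a bounded density, (i) follows.

For (ii), suppose in addition that $f$ is supported in a fixed compact subset of $(0,\infty)$. Then $f$ and $f^\flat$ are $O(n^{-\infty})$ on $[0,2n^{-\ep/16}]$. By the second assertion of Proposition \ref{high}, the indicator of $\cG$ can be removed from \eqref{sm}. Let $F$ be the primitive of $f$ that vanishes at $0$. Applying Theorem \ref{weak} to $(F^\flat)'=f^\flat$ gives
\[
|\E f(Z)-\E f(\cZ)|\lesssim r_n\|f\|_{L^1}+O(n^{-\infty}).
\]
Now approximate the indicator of $[e^y,e^{y+\ell}]$ from above and below, with transitions of width $\ell/n$. This proves (ii). \qed

\textit{Proof of Theorem \ref{T2}.}
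The variable $\log Z$ is the sum of $\log w(0,0)$ and an independent variable. So $\varrho_n$ satisfies the same shift estimate as $g_n$. By Lemma \ref{IBP}, $\bar\varrho_n'$ is bounded in $L^1\cap L^\infty$.

If $q=\infty$, take $\ell$ to be a large negative power of $n$ in Theorem \ref{T1}(ii), and divide by $\ell$.

If $q=1$, let $v$ be a Borel function with $|v|\le1$, and let $\tilde v$ be its average over shifts in $[0,n^{-L'}]$. For large $L'$, replacing $v$ by $\tilde v$ changes $\E v(\log Z)$ and $\E v(\log\cZ)$ by $O(1/n)$. Apply \eqref{lip} to $f(x)=\tilde v(\log\max(x,1/n))$. The truncation costs $O(r_n)$, by Theorem \ref{T1}(i) and \eqref{neg}. Taking the supremum over $v$ completes the proof. \qed

\subsection{Optimality of the rates}
Let $\zeta$ be a smooth compactly supported function equal to $1$ on $[-1,1]$. For $x_0\ge1$ put $f_j(x)=x^j\zeta(x/x_0)$. Then $f_j^{(j)}=j!$ on $[-x_0,x_0]$, and $f_j^{(j)}$ is bounded uniformly in $x_0$. For any two random variables,
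\[
|\E f_j(X)-\E f_j(X')|\le\|f_j'\|_{L^1}\,d_K(X,X').
\]

\textit{Proof of Theorem \ref{T1}(iii).}
Use \eqref{lind} with $f=f_3$. All weights are now positive, so $U_z\ge0$. By Jensen's, Cauchy--Schwarz and Chebyshev's inequalities,
\[
\E_z[f_3'''(Z)U_z^3]\ge6(\E U_z)^3-Cv_z^3/x_0 .
\]
Here $\E U_z$ is the probability that $S$ visits $z=(i,x)$. It is at least $c\,i^{-1/2}$ when $1\le i\le n/2$ and $|x|\le\sqrt i$. Hence $\sum_z(\E U_z)^3\gtrsim\log n$. By \eqref{sums}, the sum in \eqref{lind} is at least $c\log n$ for a fixed large $x_0$. Therefore $|\E f_3(Z_n)-\E f_3(Z_n')|\gtrsim r_n$. \qed

\textit{Proof of Corollary \ref{C1}.}
As for the term $I_1$ in \eqref{dec},
\[
\partial_\gamma\E f(\cZ_\gamma)=\gamma^{-1}\E\big[f''(\cZ_\gamma)\|D\cZ_\gamma\|^2\big].
\]
Let $\gamma$ range over a compact interval in $(0,\infty)$. The proof of Lemma \ref{IBP} is uniform in such $\gamma$, and bounds the right side by $C\|f\|_\infty$. For $f=f_2$ and large $x_0$, the right side is bounded below by a positive constant. Hence $d_K(\cZ_\gamma,\cZ_{\gamma'})\asymp|\gamma-\gamma'|$ on that interval.

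For the weights \eqref{tilt}, $\sigma^2/(1+\sigma^2)=1-e^{2\Lambda(\beta)-\Lambda(2\beta)}$. Expanding in $\beta$ gives
\[
\gamma_n^2=2\hat\beta^2\Big(1+c_3\hat\beta\,n^{-1/4}+\frac{7c_4-6}{12}\,\hat\beta^2n^{-1/2}+O(n^{-3/4})\Big).
\]
The corollary follows from Theorem \ref{T1}(i) and the triangle inequality. \qed

\section*{Appendix}

\subsection*{Proof of Lemma \ref{Green}}
For a site $(i,x)$ with $i\ge1$,
\[
|p(i,x)/2-G(i,x)|\lesssim i^{-3/2}e^{-x^2/4i}\lesssim E_3(i,x).
\]
This follows from Stirling's formula when $|x|\le i^{3/4}$, and from $p(i,x)\le e^{-x^2/2i}$ otherwise. For $\tau\ge1$ we also have
\[
|\partial_y^l\partial_\tau^kG|\lesssim E_{1+l+2k},\qquad|\partial_y^l\partial_\tau^kG^2|\lesssim E_{2+l+2k}.
\]
If the rows of $z$ and $z'$ differ by at least $2$, then (a) follows from the mean value theorem. Part (b) follows from Taylor's formula around $z'-z$, because the terms linear in the spatial displacement average to zero over the cells. If the rows differ by at most $1$, then $\tau<2$ and $K_1$ is bounded with bounded support. In that case (a) is immediate, and (b) holds because $G$ and $G^2$ are locally integrable with Gaussian decay. The argument for $\phi_j$ is the same.

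For (c), let $u_i=\sum_xp(i,x)^2=\binom{2i}i4^{-i}$. For $J\ge1$,
\[
\sum_{i=0}^Ju_i=(2J+1)u_J=2\sqrt{J/\pi}+O(J^{-1/2}),\qquad\int_0^t\!\!\int G^2=\sqrt{t/\pi}.
\]
Therefore
\[
\sum Q=\sum_{i=1}^Ju_i-2\int_0^1\sqrt{\frac{J+t}\pi}\ud t,\qquad\sum Q^\circ=\frac12\sum_{i=0}^Ju_i-\sqrt{\frac{J+1}\pi}.
\]
Since $u_0=1$, both claims follow. \qed

\subsection*{Proof of Lemma \ref{conv}}
Let $P_r(y)=r/(\pi(r^2+y^2))$ be the Cauchy density, so that $M^2\asymp\tau^{-1/2}P_{\sqrt\tau}$. If $\tau_0+\dots+\tau_j=\tau$, then
\[
P_{\sqrt{\tau_0}}*\dots*P_{\sqrt{\tau_j}}=P_{\sqrt{\tau_0}+\dots+\sqrt{\tau_j}}\le\sqrt{j+1}\,P_{\sqrt\tau}.
\]
The first bound in (a) now follows from the Dirichlet integral in time. The other two follow from $R^2\lesssim(1+\tau)^{-1}M^2$ and
\[
\int_0^\tau(1+t)^{-1}t^{-1/2}(\tau-t)^{-1/2}\ud t\lesssim\tau^{-1/2},\qquad\int_0^\infty(1+t)^{-1}t^{-1/2}\ud t<\infty .
\]

In the line case, (b) follows from Fubini's theorem and \eqref{norms}. In the point case, one of the three time lags $t_a$, $t_b-t_a$, $T-t_b$ is at least $T/3$. Bounding that factor by its supremum and integrating the other two gives
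\[
\iint_{t_a<t_b} k_1(a)k_2(b-a)k_3(a_*-b)\lesssim n^{-3/2}[k_1][k_2][k_3].
\]
The analogous bound holds for two factors. Apply these bounds with $M^2$ or $\tau^{-1/4}M^2$ at the endpoints, and use \eqref{norms}. The last assertion of (b) holds because $e_\pm\gtrsim\kappa$. \qed

\end{document}
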